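\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\xor}{\mathsf{XOR}}
\newcommand{\wh}{\widehat}
\newcommand{\spar}{\mathrm{spar}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\runs}{\mathrm{runs}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}
\title{The Littlewood problem on the Boolean cube\\ and the rank of \textsf{XOR} functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The spectral norm of $f$ is the factorization norm of the communication matrix of $f\circ\xor$. We show that integrality of $f$ ties this norm closely to the arithmetic of its Fourier coefficients. This gives the following results, none of which assumes any symmetry.
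\begin{itemize}
\item We solve the Littlewood problem in $\F_2^n$ up to an absolute constant. For every $m$, the least spectral norm of a set of size $m$ has the order of the number of runs of ones in the binary expansion of $m$. In particular, a set of density as close as possible to $1/3$ has spectral norm $\Omega(n)$. This is optimal, and improves exponentially on the $\Omega(\log n)$ bound of Sanders \cite{San07}.
\item A Boolean function of $\F_2$-degree $d\ge1$ and spectral norm $M$ has fewer than $(2M)^d$ nonzero Fourier coefficients. The exponent is optimal up to a constant factor. Known parity decision tree bounds give an exponent that is exponential in $d$.
\item A Boolean matrix of factorization norm $\gamma$ and rank $\rho$ over some prime field has real rank $(2\rho)^{O(\log 2\gamma)}$. This too is tight.
\item A Boolean function with $k$ nonzero Fourier coefficients is a signed sum of $(2k)^{O(\log 2k)}$ indicators of affine subspaces. Consequently the Green--Sanders theorem holds with a quasi-polynomial bound whenever the $\F_2$-degree is polylogarithmic in the spectral norm.
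\end{itemize}
\end{abstract}

\section{Introduction}

In the communication problem $f\circ\xor$, Alice holds $x\in\F_2^n$, Bob holds $y\in\F_2^n$, and they must evaluate $f(x+y)$. Several standard measures of this problem can be read off from the Fourier expansion of $f$. The rank of its matrix is the number of nonzero coefficients. Its factorization norm is the sum of their absolute values, which is called the spectral norm or \emph{weight} of $f$. Chattopadhyay and Mande \cite{CM17} showed that its discrepancy is determined, up to a constant factor, by the least weight of a polynomial that sign represents $f$ with unit margin. They also estimated this quantity and the approximate weight for all symmetric functions. The exact weight of symmetric functions had been characterized by Ada, Fawzi and Hatami \cite{AFH12}.

Without symmetry, much less is understood about what makes the weight large. Green and Sanders \cite{GS08} proved that a Boolean function of weight $M$ is a signed sum of indicators of subspaces, with a number of terms that depends only on $M$. Their bound was doubly exponential, and Sanders \cite{San19} reduced it to $\exp(M^{3+o(1)})$. One would like a polynomial bound.

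Counting provides a basic test. The size of a signed sum of $L$ subspaces is a signed sum of $L$ powers of two. A polynomial bound would therefore force every set of density as close as possible to $1/3=0.010101\ldots$ to have weight $n^{\Omega(1)}$. Sanders \cite{San07} studied this question and proved a lower bound of $\Omega(\log n)$, while the natural example has weight $O(n)$. More generally, one may ask for the least weight of a set of any prescribed size. Over the integers this is Littlewood's problem. It was solved by Konyagin \cite{Kon81} and by McGehee, Pigno and Smith \cite{MPS81}, who showed that intervals are optimal up to a constant factor. Our main theorem is the corresponding statement for $\F_2^n$.

A second question is when small weight implies small rank. Equality has weight one and full rank, so some further hypothesis is needed. Tsang, Wong, Xie and Zhang \cite{TWXZ13} considered functions of $\F_2$-degree $d$ and weight $M$, and constructed parity decision trees of depth $O(2^{d^2/2}\log^{d-2}M)$. Zhang \cite{Zha26} recently improved the depth to $O(4^d\log M)$, which gives rank $M^{O(4^d)}$. We determine the right exponent. We also prove a version for arbitrary communication matrices, and use these bounds to decompose functions into subspaces.

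\subsection{Our Results}

Logarithms are to base two. We write $wt(f)=\sum_\alpha|\wh f(\alpha)|$, and $\spar(f)$ for the number of nonzero Fourier coefficients of $f$.

\subsubsection{Weight of sets of a given size}

\begin{definition}[Runs]
For a positive integer $m$, let $\runs(m)$ be the number of maximal blocks of consecutive ones in its binary expansion.
\end{definition}

\begin{theorem}[Littlewood problem in $\F_2^n$]\label{thm:little}
For all $n$ and all $1\le m\le 2^n$,
\[
\frac{\runs(m)}{12}\ \le\ \min_{A\subseteq\F_2^n,\ |A|=m} wt(1_A)\ \le\ 2\,\runs(m).
\]
The upper bound holds for the first $m$ strings in lexicographic order.
\end{theorem}

\begin{cor}\label{cor:third}
If the density of $A\subseteq\F_2^n$ is within $2^{-k}$ of $1/3$ for an integer $k$, then $wt(1_A)\ge (k-3)/24$.
\end{cor}

Taking $k=n$ shows that the answer to the question studied in \cite{San07} is $\Theta(n)$.

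The density is only one Fourier coefficient. If $f$ is a signed sum of $L$ affine subspaces, then all its coefficients are built from the same $L$ powers of two. We show that a conclusion of this kind always holds, with a number of powers that is linear in the weight.

\begin{theorem}[Common digits]\label{thm:digits}
For every $f:\F_2^n\to\Z$ there is a set $J$ of at most $24\,wt(f)$ positive integers such that every Fourier coefficient of $f$ has the form
\[
\wh f(\alpha)=z_\alpha+\sum_{j\in J}\epsilon_{\alpha,j}\,2^{-j},\qquad z_\alpha\in\Z,\quad \epsilon_{\alpha,j}\in\{-1,0,1\}.
\]
\end{theorem}

\subsubsection{Rank of $\xor$ functions}

\begin{theorem}\label{thm:spar}
Let $f:\F_2^n\to\{-1,1\}$ have $\F_2$-degree at most $d$, where $d\ge1$, and put $\ell=\lceil\log wt(f)\rceil$. Then
\[
\spar(f)\le 2^{d\ell}<(2\,wt(f))^d .
\]
Moreover, every Fourier coefficient of $f$ is an integer multiple of $2^{-(d-1)\ell}$.
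\end{theorem}

The first inequality is an equality for Inner Product, where $d=2$. For every $d\ge2$ there are functions of arbitrarily large weight with $\spar(f)\ge wt(f)^{d/\log 3}$.

\subsubsection{Rank of general matrices}

For arbitrary matrices, the factorization norm $\gamma_2$ takes the place of the weight, and the rank $\rk_p$ over $\F_p$ takes the place of the degree. We write $\rk$ for real rank.

\begin{theorem}\label{thm:rank}
Let $A$ be a nonzero $0/1$ matrix and let $p$ be any prime. Then
\[
\rk(A)\le 2\,\big(\rk_p(A)+1\big)^{4\log\gamma_2(A)+1}.
\]
\end{theorem}

The exponent is tight up to a constant factor. The two theorems give equivalent forms of the log-rank conjecture of Lov\'asz and Saks \cite{LS88} that do not mention real rank.

\begin{cor}\label{cor:logrank}
Let $D$ denote deterministic communication complexity.
\begin{enumerate}
\item The log-rank conjecture holds if and only if $D(A)\le\big(2+\log\gamma_2(A)+\log\rk_2(A)\big)^{O(1)}$ for all nonzero $0/1$ matrices $A$.
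\item It holds for $\xor$ functions if and only if $D(f\circ\xor)\le\big(2+\deg_2(f)+\log wt(f)\big)^{O(1)}$ for all $f:\F_2^n\to\{-1,1\}$.
\end{enumerate}
\end{cor}

\subsubsection{Signed sums of subspaces}

\begin{definition}[Signed subspace number]
For $f:\F_2^n\to\Z$, let $L(f)$ be the least $L$ such that $f=\sum_{i=1}^L\pm1_{V_i}$ for affine subspaces $V_i$, with repetitions allowed.
\end{definition}

Together with the theorem of Hatami, Hosseini and Lovett \cite{HHL18}, the log-rank conjecture would give every Boolean function of sparsity $k$ a parity decision tree of depth polylogarithmic in $k$. Then $L(f)$ would be quasi-polynomial in $k$. We prove this consequence unconditionally.

\begin{theorem}\label{thm:signed}
\hspace{1em}
\begin{enumerate}
\item If $f:\F_2^n\to\Z$ has sparsity $k\ge1$, then $L(f)\le 2\,wt(f)\,(2k+1)^{\lceil\log k\rceil}$. The subspaces can be taken to have codimension at most $\lceil\log k\rceil+1$.
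\item If $f:\F_2^n\to\{-1,1\}$ has weight $M$ and $\F_2$-degree at most $d$, where $d\ge 1$, then
\[
L(f)\le 2M\,(2^{d+1}M^2+1)^{(d-1)\lceil\log M\rceil}.
\]
\end{enumerate}
\end{theorem}

The closest analogue of Part 1 that we know is due to Hambardzumyan, Lovett and Shirley \cite{HLS25}, who express low-rank Boolean matrices as short signed sums of rectangles. Their rectangles need not have any linear structure.

\begin{remark}
Theorem~\ref{thm:little} settles its problem up to a constant factor. The other results fall short of the larger questions that motivate them. We do not prove the log-rank conjecture, even for $\xor$ functions. Nor do we prove a quasi-polynomial Green--Sanders theorem for functions of unrestricted degree.
\end{remark}

\subsection{Proof outline}

All the proofs are elementary. Each rests on a sum or a determinant that has to be an integer.

\subsubsection{Sets of a given size}

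Add up the values of an integer-valued $f$ over a random affine cube of dimension $t$. The result is an integer with mean $2^t\wh f(0)$. If this mean is far from every integer, then the other Fourier coefficients must make up the difference on every cube.

A coefficient much larger than $2^{-t}$ contributes to this sum only rarely. Coefficients much smaller than $2^{-t}$ contribute little variance in proportion to their total size. So the difference can be charged to the coefficients of size close to $2^{-t}$, with charges that decay geometrically on both sides. Summing over $t$ charges each coefficient only a constant times its absolute value. Thus every change of digit in the density costs a constant amount of weight.

\subsubsection{Rank}

For Theorem~\ref{thm:spar} we use a cube of dimension $t=\lceil\log\spar(f)\rceil$ that isolates a single coefficient. This isolation idea underlies the granularity theorem of Gopalan et al.~\cite{GOSSW11}. McEliece's theorem \cite{McE72} shows that the sum over the cube is divisible by $2^{\lceil t/d\rceil}$. Every nonzero coefficient is therefore noticeably larger than $1/\spar(f)$, which forces the weight up.

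For Theorem~\ref{thm:rank} we estimate a nonzero minor in two ways. Small factorization norm makes its absolute value small. Small rank modulo $p$, combined with the modulus amplification of Toda \cite{Tod91} and Beigel and Tarui \cite{BT94}, makes it divisible by a large power of $p$. Playing the integrality of a determinant against its size is a familiar device. It appears, for example, in L\"uck's approximation theorem \cite{Luc94}.

\subsubsection{Signed sums}

Taking a difference along one coordinate preserves integrality and removes a factor of two from the denominators of the Fourier coefficients. After a few such steps the coefficients are integers, and the Fourier expansion is itself a signed sum of subspaces. A telescoping identity then recovers $f$.

\section{Preliminaries}

We write $\|\theta\|$ for the distance from a real number $\theta$ to the nearest integer.

\subsection{Fourier analysis}

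Let $p$ be prime. The characters of $\F_p^n$ are $\chi_\alpha(x)=e^{2\pi i\langle\alpha,x\rangle/p}$. They are orthonormal under the uniform distribution, and $f=\sum_\alpha\wh f(\alpha)\chi_\alpha$ with $\wh f(\alpha)=\E_x f(x)\overline{\chi_\alpha(x)}$. Unless stated otherwise, $p=2$.

The weight is a norm, and $|f(x)|\le wt(f)$ for every $x$. The indicator of an affine subspace has weight one. Weight and sparsity are both multiplicative for products of functions on disjoint sets of variables. If $f$ takes values in $\{-1,1\}$, then $wt(f)\le\sqrt{\spar(f)}$ by Parseval's identity and Cauchy--Schwarz.

For a tuple $h=(h_1,\dots,h_t)$ of vectors, write $\beta\perp h$ if $\langle\beta,h_i\rangle=0$ for all $i$. The $h_i$ need not be linearly independent.

\begin{fact}\label{fact:cube}
For all $f:\F_p^n\to\R$ and all $x,h_1,\dots,h_t\in\F_p^n$,
\[
\sum_{w\in\F_p^t}f\Big(x+\sum_{i}w_ih_i\Big)=p^t\sum_{\beta\perp h}\wh f(\beta)\chi_\beta(x).
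\]
\end{fact}

\begin{proof}
For $f=\chi_\beta$ the left side is $\chi_\beta(x)\prod_i\sum_{w_i}\chi_\beta(h_i)^{w_i}$. The $i$th factor is $p$ if $\langle\beta,h_i\rangle=0$, and is zero otherwise. The general case follows by linearity.
\end{proof}

\subsection{Polynomials}

Every $f:\F_2^n\to\{-1,1\}$ equals $(-1)^P$ for a unique multilinear polynomial $P$ over $\F_2$. We let $\deg_2(f)$ be the degree of $P$. We use the standard fact that a nonzero multilinear polynomial of degree at most $e$ is nonzero on at least a $2^{-e}$ fraction of $\F_2^n$. We also need the following classical theorem, whose short proof we recall.

\begin{lemma}[McEliece \cite{McE72}]\label{lem:mce}
If $Q$ is a polynomial on $\F_2^t$ of degree at most $d$, where $d\ge1$, then $\sum_{w}(-1)^{Q(w)}$ is divisible by $2^{\lceil t/d\rceil}$.
\end{lemma}

\begin{proof}
Let $q_1,\dots,q_s$ be the monomials of $Q$, regarded as functions with values in $\{0,1\}\subseteq\Z$. Then
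\[
(-1)^Q=\prod_i(1-2q_i)=\sum_{I\subseteq[s]}(-2)^{|I|}\prod_{i\in I}q_i .
\]
The term indexed by $I$ depends on at most $d|I|$ variables. Its sum over $w$ is therefore divisible by $2^{|I|+\max\{0,\,t-d|I|\}}$. This exponent is an integer and is at least $t/d$.
\end{proof}

\subsection{Communication complexity}

\begin{definition}[Factorization norm]
For a real matrix $A$, let $\gamma_2(A)$ be the least $\gamma$ for which there are vectors $u_x,v_y$ of Euclidean length at most $\sqrt\gamma$ with $A_{x,y}=\langle u_x,v_y\rangle$.
\end{definition}

This is a norm, it is submultiplicative under tensor products, and it is at least the largest absolute value of an entry. For $0/1$ matrices it is known that $\gamma_2(A)\le\sqrt{\rk(A)}$. The matrix $(f(x+y))_{x,y}$ of $f\circ\xor$ has rank $\spar(f)$ and factorization norm $wt(f)$. See \cite{LS09} for background. The log-rank conjecture asserts that $D(A)\le(2+\log\rk(A))^{O(1)}$.

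\section{Weight and binary digits}

This section proves Theorems~\ref{thm:little} and~\ref{thm:digits}. The inequality behind them holds over every prime field.

\subsection{An inequality across scales}

\begin{definition}[Weight at a scale]
For $f:\F_p^n\to\R$ and an integer $t\ge0$, put
\[
\mu_t(f)=\sum_{\beta\in\F_p^n}\min\Big\{\frac{1}{4p^{t}},\ p^t|\wh f(\beta)|^2\Big\}.
\]
\end{definition}

We first show that a density which is far from the multiples of $p^{-t}$ requires weight at scale $t$.

\begin{lemma}\label{lem:scale}
If $f:\F_p^n\to\Z$, then $\|p^t\wh f(0)\|^2\le\mu_t(f)$ for every $t\ge0$.
\end{lemma}

\begin{proof}
Call a nonzero $\beta$ \emph{large} if $|\wh f(\beta)|>1/(2p^t)$, and \emph{small} otherwise. Choose $x,h_1,\dots,h_t\in\F_p^n$ independently and uniformly. Each nonzero $\beta$ satisfies $\Pr[\beta\perp h]=p^{-t}$. Let $B$ be the event that $\beta\perp h$ for some large $\beta$, and let
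\[
Y=p^t\sum_{\beta\text{ small},\ \beta\perp h}\wh f(\beta)\chi_\beta(x).
\]
If $B$ does not occur, then Fact~\ref{fact:cube} gives
\[
p^t\wh f(0)+Y=\sum_{w\in\F_p^t}f\Big(x+\sum_iw_ih_i\Big)\in\Z,
\]
so $\|p^t\wh f(0)\|\le|Y|$. The distance to the nearest integer is always at most $1/2$. Hence, for every outcome,
\begin{equation}\label{eq:pointwise}
\|p^t\wh f(0)\|^2\le\tfrac14\,1_B+|Y|^2 .
\end{equation}
A union bound gives $\Pr[B]\le\sum_{\beta\text{ large}}p^{-t}$. To compute $\E|Y|^2$, average first over $x$, using orthonormality, and then over $h$:
\[
\E|Y|^2=p^{2t}\sum_{\beta\text{ small}}|\wh f(\beta)|^2\Pr[\beta\perp h]=\sum_{\beta\text{ small}}p^t|\wh f(\beta)|^2 .
\]
Taking expectations in \eqref{eq:pointwise}, we obtain
\[
\|p^t\wh f(0)\|^2\le\sum_{\beta\text{ large}}\frac1{4p^t}+\sum_{\beta\text{ small}}p^t|\wh f(\beta)|^2 .
\]
Each summand is the minimum that appears in the definition of $\mu_t(f)$.
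\end{proof}

Next we show that different scales use essentially different parts of the weight.

\begin{lemma}\label{lem:sum}
For every $f:\F_p^n\to\R$, we have $\sum_{t\ge0}\mu_t(f)\le\frac32\,wt(f)$.
\end{lemma}

\begin{proof}
Fix $\beta$ with $c=|\wh f(\beta)|>0$, and put $u_t=2cp^t$ for $t\in\Z$. The contribution of $\beta$ to $\mu_t(f)$ is $\frac c2\min\{1/u_t,u_t\}$. Let $u$ be the unique term of this sequence that lies in $[1,p)$. Summing two geometric series gives
\[
\sum_{t\in\Z}\min\{1/u_t,u_t\}=\frac{p/u+u}{p-1}\le\frac{p+1}{p-1}\le3 .
\]
So $\beta$ contributes at most $3c/2$ in total. Now sum over $\beta$.
\end{proof}

Combining the two lemmas gives our main inequality.

\begin{theorem}\label{thm:ineq}
For every prime $p$ and every $f:\F_p^n\to\Z$,
\[
\sum_{t\ge0}\big\|p^t\,\E f\big\|^2\le\frac32\,wt(f).
\]
\end{theorem}

\subsection{Sets of a given size}

\begin{proof}[Proof of Theorem~\ref{thm:little}]
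Write $r=\runs(m)$. We begin with the lower bound. Let $|A|=m$, and replace $A$ by $A\times\{(0,0)\}\subseteq\F_2^{n+2}$. This does not change the weight. The density is now
\[
\delta=m/2^{n+2}=\sum_{i\ge1}b_i2^{-i},
\]
where the expansion terminates and $b_1=0$. Every run of ones is preceded and followed by a zero. So there are exactly $2r$ integers $t\ge0$ with $b_{t+1}\ne b_{t+2}$. For each of them the fractional part of $2^t\delta$ lies in $[1/4,3/4)$, and hence $\|2^t\delta\|\ge1/4$. By Theorem~\ref{thm:ineq},
\[
\frac{2r}{16}\le\frac32\,wt(1_A).
\]
This is the required bound.

For the upper bound, identify $\F_2^n$ with the integers in $[0,2^n)$ by binary expansion. An interval $[z,z+2^a)$ with $2^a\mid z$ is then a subcube, and has weight one. Write
\[
m=\sum_{i=1}^r(2^{a_i}-2^{c_i}),\qquad a_1>c_1>a_2>c_2>\dots>a_r>c_r\ge0,
\]
with one summand for each run. We may assume $m<2^n$, so that $a_1\le n$. Let $m_i$ be the sum of the first $i$ summands, with $m_0=0$. Then $2^{a_i}\mid m_{i-1}$ and $2^{c_i}\mid m_i$, and
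\[
1_{[m_{i-1},\,m_i)}=1_{[m_{i-1},\,m_{i-1}+2^{a_i})}-1_{[m_i,\,m_i+2^{c_i})}.
\]
Adding these identities gives $wt(1_{[0,m)})\le2r$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:third}]
Let $\delta$ be the density of $A$. We have $\|2^t/3\|=1/3$ for every $t\ge0$. Thus $\|2^t\delta\|\ge1/3-1/16>1/4$ for $0\le t\le k-4$. Theorem~\ref{thm:ineq} gives $(k-3)/16\le\frac32\,wt(1_A)$.
\end{proof}

\begin{remark}
For odd $p$, density $1/2$ plays the same role. Suppose $A\subseteq\F_p^n$ has size $(p^n\pm1)/2$ and density $\delta$. Then $\|p^t\delta\|=\frac12(1-p^{t-n})\ge\frac13$ for $0\le t<n$. Hence $wt(1_A)\ge2n/27$.
\end{remark}

\subsection{All coefficients at once}

\begin{proof}[Proof of Theorem~\ref{thm:digits}]
Let $J=\{t+1: t\ge0,\ \mu_t(f)\ge1/16\}$. By Lemma~\ref{lem:sum}, $|J|\le24\,wt(f)$.

Fix $\alpha$ and put $\theta=\wh f(\alpha)$. The function $f\chi_\alpha$ is integer-valued and has mean $\theta$. Its Fourier coefficients are a permutation of those of $f$, so $\mu_t(f\chi_\alpha)=\mu_t(f)$. By Lemma~\ref{lem:scale}, $\|2^t\theta\|<1/4$ whenever $t+1\notin J$.

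Let $R_t=\lfloor2^t\theta+1/2\rfloor$. Then $R_{t+1}-2R_t\in\{-1,0,1\}$, and this difference is zero when $\|2^t\theta\|<1/4$. Since $R_t/2^t\to\theta$, telescoping gives
\[
\theta=R_0+\sum_{t\ge0}(R_{t+1}-2R_t)\,2^{-(t+1)} .
\]
Only the terms with $t+1\in J$ can be nonzero.
\end{proof}

\section{Weight and rank}

We now combine integrality with divisibility, first for $\xor$ functions and then for general matrices.

\subsection{$\xor$ functions}

\begin{lemma}\label{lem:isolate}
Let $f:\F_2^n\to\R$ have sparsity $k\ge1$, and put $t=\lceil\log k\rceil$. For each $\alpha$ with $\wh f(\alpha)\ne0$ there are $h_1,\dots,h_t\in\F_2^n$ such that
\[
2^t\wh f(\alpha)=\sum_{w\in\F_2^t}(f\chi_\alpha)\Big(\sum_iw_ih_i\Big).
\]
In particular, if $f$ is integer-valued then all its Fourier coefficients lie in $2^{-t}\Z$.
\end{lemma}

\begin{proof}
The Fourier support of $f\chi_\alpha$ consists of $0$ and $k-1$ nonzero vectors. For uniformly random $h$, the expected number of these nonzero vectors $\beta$ with $\beta\perp h$ is $(k-1)2^{-t}<1$. Fix an $h$ for which there are none, and apply Fact~\ref{fact:cube} to $f\chi_\alpha$ at $x=0$.
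\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spar}]
Put $k=\spar(f)$, $t=\lceil\log k\rceil$ and $a=\lceil t/d\rceil$. The summand in Lemma~\ref{lem:isolate} has the form $(-1)^{Q(w)}$ with $\deg Q\le d$. By Lemma~\ref{lem:mce}, every Fourier coefficient of $f$ lies in $2^{a-t}\Z$. Since $k>2^{t-1}$,
\[
wt(f)\ge k\,2^{a-t}>2^{a-1}.
\]
Thus $a-1<\log wt(f)\le\ell$, and so $a\le\ell$. It follows that $t\le da\le d\ell$, which bounds the sparsity. It also follows that $t-a\le(d-1)a\le(d-1)\ell$, which bounds the denominators.
\end{proof}

\subsection{General matrices}

We need an upper bound on minors, a divisibility statement for them, and a way to raise the modulus.

\begin{lemma}\label{lem:detup}
Every $r\times r$ submatrix $B$ of $A$ satisfies $|\det B|\le\gamma_2(A)^r$.
\end{lemma}

\begin{proof}
Put $\gamma=\gamma_2(A)$, and write $B=UV^T$ where all rows of $U$ and $V$ have length at most $\sqrt\gamma$. The Cauchy--Binet formula and Cauchy--Schwarz give $(\det B)^2\le\det(UU^T)\det(VV^T)$. By Hadamard's inequality, each factor is at most $\gamma^r$.
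\end{proof}

\begin{lemma}\label{lem:detdiv}
Let $B,N$ be integer $r\times r$ matrices with $B\equiv N\pmod q$, and let $R$ be an integer with $\rk(N)\le R\le r$. Then $q^{r-R}$ divides $\det B$.
\end{lemma}

\begin{proof}
Write $B=N+qE$ with $E$ integral, and expand the determinant multilinearly in the columns. A term that takes more than $R$ columns from $N$ vanishes. Every other term takes at least $r-R$ columns from $qE$.
\end{proof}

\begin{lemma}\label{lem:amplify}
Let $A$ be a $0/1$ matrix with $\rk_p(A)=\rho$. For every $j\ge1$ there is an integer matrix $N\equiv A\pmod{p^j}$ with $\rk(N)\le(\rho+1)^{2j-1}$.
\end{lemma}

\begin{proof}
Lift a rank factorization of $A$ over $\F_p$ to the integers. This gives an integer matrix $C\equiv A\pmod p$ that is a sum of $\rho$ matrices of rank one. Consider
\[
T(z)=\sum_{i=j}^{2j-1}\binom{2j-1}{i}z^i(1-z)^{2j-1-i}.
\]
In $\Z[z]$, the polynomial $T$ is divisible by $z^j$. By the binomial theorem, $1-T$ is the same sum taken over $0\le i<j$, so it is divisible by $(1-z)^j$. Hence the matrix $N_{x,y}=T(C_{x,y})$ is congruent to $A$ modulo $p^j$.

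An entrywise product of rank-one matrices has rank at most one. There are at most $(\rho+1)^{2j-1}$ monomials of degree at most $2j-1$ in the $\rho$ summands of $C$. This gives the bound on $\rk(N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Put $\gamma=\gamma_2(A)\ge1$, $\rho=\rk_p(A)$ and $r=\rk(A)$. Choose $j=\lfloor2\log\gamma\rfloor+1$, so that $p^j>\gamma^2$, and let $R=(\rho+1)^{2j-1}$. Suppose that $r>2R$. Let $B$ be a nonsingular $r\times r$ submatrix of $A$. By Lemmas~\ref{lem:amplify} and~\ref{lem:detdiv}, the nonzero integer $\det B$ is divisible by $p^{j(r-R)}$. Therefore
\[
|\det B|\ge p^{jr/2}>\gamma^r,
\]
which contradicts Lemma~\ref{lem:detup}. So $r\le2R$. The theorem follows because $2j-1\le4\log\gamma+1$.
\end{proof}

\subsection{Tightness}

\begin{claim}
For all $d\ge2$ and $s\ge1$, there is a function $f$ of $\F_2$-degree $d$ with $\spar(f)=2^{ds}$ and $2^s\le wt(f)\le3^s$. When $d=2$, its weight is exactly $2^s$.
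\end{claim}

\begin{proof}
The function $1-2x_1x_2\cdots x_d$ has principal coefficient $1-2^{1-d}$. All its other $2^d-1$ coefficients have absolute value $2^{1-d}$. So its sparsity is $2^d$ and its weight is $3-2^{2-d}$. Take the product of $s$ copies on disjoint sets of variables.
\end{proof}

\begin{claim}
For all $m\ge3$ and $s\ge1$, there is a $0/1$ matrix $A$ with $\gamma_2(A)\le3^s$, $\rk_2(A)\le sm$ and $\rk(A)\ge m^s-1$.
\end{claim}

\begin{proof}
For $x,y\in[m]^s$, let $A_{x,y}$ be the parity of the number of indices $i$ with $x_i=y_i$. Over $\F_2$ this is a sum of $s$ matrices of rank $m$. Writing $\mathbf 1$ for an all-ones matrix, over $\R$ we have $\mathbf 1-2A=(\mathbf 1-2I_m)^{\otimes s}$. The matrix $\mathbf 1-2I_m$ is invertible, since its eigenvalues are $m-2$ and $-2$. Its factorization norm is at most $3$. The remaining two bounds follow.
\end{proof}

For $s\le m$, this family has $\log\rk(A)=\Omega\big(\log(2\gamma_2(A))\cdot\log(2\,\rk_2(A))\big)$, which matches Theorem~\ref{thm:rank}.

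\subsection{The log-rank conjecture}

\begin{proof}[Proof of Corollary~\ref{cor:logrank}]
Both $\gamma_2(A)$ and $\rk_2(A)$ are at most $\rk(A)$. Together with Theorem~\ref{thm:rank}, this shows that $2+\log\rk(A)$ and $2+\log\gamma_2(A)+\log\rk_2(A)$ are polynomially related. Part 1 follows.

For Part 2, put $d=\deg_2(f)$. Functions with $d\le1$ have constant communication complexity, so assume $d\ge2$. We recall why $\spar(f)\ge2^d$ \cite{BC99}. Keep the variables of one monomial of degree $d$ and set the others to zero. This does not increase the sparsity. The product of the restricted function with any character takes the value $-1$ an odd number of times. Since $2^{d-1}$ is even, none of these products is balanced. So all $2^d$ Fourier coefficients of the restriction are nonzero. With Theorem~\ref{thm:spar}, we get
\[
\max\{d,\ 2\log wt(f)\}\ \le\ \log\spar(f)\ \le\ d\,\lceil\log wt(f)\rceil .
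\]
Since $\spar(f)$ is the rank of $f\circ\xor$, Part 2 follows.
\end{proof}

\section{Signed sums of subspaces}

It remains to turn bounds on denominators into decompositions. The \emph{Fourier dimension} of $f$ is the dimension of the span of its Fourier support.

\subsection{Clearing denominators}

\begin{lemma}\label{lem:clear}
Let $f:\F_2^n\to\Z$ have Fourier dimension at most $m$. Suppose all its Fourier coefficients lie in $2^{-g}\Z$, for an integer $g\ge0$. Then $f$ is a signed sum of at most $2\,wt(f)\,(2m+1)^g$ indicators of affine subspaces, each of codimension at most $g+1$.
\end{lemma}

\begin{proof}
After an invertible linear change of variables, $f$ depends on at most $m$ coordinates. So we may assume that its domain is $\F_2^m$. We use induction on $g$.

If $g=0$, then $f$ is a signed sum of $wt(f)$ characters. Each character is either the constant one or the difference of the indicators of two affine hyperplanes.

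Let $g\ge1$. For $i\in[m]$, define a function on $\F_2^m$ by
\[
f_i(x)=f(x_1,\dots,x_{i-1},1,0,\dots,0)-f(x_1,\dots,x_{i-1},0,0,\dots,0).
\]
Switching on the coordinates of $x$ one at a time gives
\begin{equation}\label{eq:tele}
f(x)=f(0)+\sum_{i=1}^m1[x_i=1]\,f_i(x).
\end{equation}
Each $f_i$ is integer-valued, and
\[
f_i(x)=-2\sum_{\alpha:\ \alpha_i=1}\wh f(\alpha)\,(-1)^{\alpha_1x_1+\dots+\alpha_{i-1}x_{i-1}} .
\]
So the Fourier coefficients of $f_i$ lie in $2^{-(g-1)}\Z$, and $wt(f_i)\le2\,wt(f)$. By induction, $f_i$ is a signed sum of at most $4\,wt(f)(2m+1)^{g-1}$ affine subspaces of codimension at most $g$. Intersecting one of them with $\{x_i=1\}$ either empties it or raises its codimension by at most one.

The constant $f(0)$ is a signed sum of $|f(0)|\le wt(f)$ copies of the whole space. Thus the number of terms that \eqref{eq:tele} produces is at most
\[
wt(f)+4m\,wt(f)(2m+1)^{g-1}\le2\,wt(f)(2m+1)^g .\qedhere
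\]
\end{proof}

\subsection{Sparse functions and functions of low degree}

For functions of low degree, the large coefficients already span the whole Fourier support.

\begin{lemma}\label{lem:dim}
If $f:\F_2^n\to\{-1,1\}$ has weight $M$ and $\F_2$-degree at most $d$, where $d\ge1$, then its Fourier dimension is at most $2^dM^2$.
\end{lemma}

\begin{proof}
Let $S=\{\alpha:|\wh f(\alpha)|\ge2^{-d}/M\}$, so that $|S|\le2^dM^2$. Let $h$ be orthogonal to every element of $S$. By Parseval's identity,
\[
\Pr_x[f(x)\ne f(x+h)]=\sum_{\langle\alpha,h\rangle=1}\wh f(\alpha)^2\le\frac{2^{-d}}{M}\cdot M=2^{-d}.
\]
Write $f=(-1)^P$. The polynomial $P(x)+P(x+h)$ has degree at most $d-1$. If it were nonzero, this probability would be at least $2^{1-d}$. So the probability is zero, and $h$ is orthogonal to the entire Fourier support. Hence that support lies in the span of $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:signed}]
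For Part 1, apply Lemma~\ref{lem:clear} with $m=k$ and $g=\lceil\log k\rceil$. This value of $g$ is allowed by Lemma~\ref{lem:isolate}.

For Part 2, apply Lemma~\ref{lem:clear} with $m=\lfloor2^dM^2\rfloor$ and $g=(d-1)\lceil\log M\rceil$. These values are allowed by Lemma~\ref{lem:dim} and Theorem~\ref{thm:spar} respectively.
\end{proof}

\end{document}
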